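# The Becker–Döring equations select the Lifshitz–Slyozov–Wagner profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the nonlinear Becker–Döring equations with supercritical mass, for the classical coefficients of Ostwald ripening and all exponentially decaying initial data. In the mass norm, the solution approaches the critical equilibrium plus the smooth self-similar solution of Lifshitz, Slyozov and Wagner (LSW). The supersaturation obeys the LSW law with the predicted constant. The main tools are an exact convexity property of the discrete dynamics and a Liouville theorem for the LSW equation.

## 1. Introduction

The Becker–Döring equations are

$$\dot c_i=J_{i-1}-J_i\quad(i\ge2),\qquad \dot c_1=-J_1-\sum_{i\ge1}J_i,\qquad J_i=a_ic_1c_i-b_{i+1}c_{i+1}. \tag{1.1}$$

We take

$$a_i=i^\alpha,\qquad b_i=a_i(z_s+q\,i^{-\alpha}),\qquad 0<\alpha<1,\quad z_s,q>0. \tag{1.2}$$

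The classical case, diffusion-limited growth in three dimensions, is $\alpha=1/3$. The mass $\varrho=\sum ic_i$ is conserved. The equilibrium of largest mass is given by $Q_1=z_s$ and $b_{i+1}Q_{i+1}=z_sa_iQ_i$, and its mass $\varrho_s$ is finite. If $\varrho>\varrho_s$, the excess mass moves to ever larger clusters. The problem is to say how.

Define the LSW profile by

$$P_*(y)=\frac{1-y^\alpha}{\alpha}-(1-y),\qquad F_*(y)=\frac{C_*}{P_*(y)}\exp\Big(-\int_0^y\frac{dy'}{P_*(y')}\Big)\quad(0\le y<1),$$

with $F_*=0$ on $[1,\infty)$ and $C_*$ chosen so that $\int yF_*\,dy=1$.

**Theorem 1.** *Let $c$ solve (1.1)–(1.2) with $c_i(0)\ge0$ and $\sum e^{\delta i}c_i(0)<\infty$ for some $\delta>0$. Assume $m:=\varrho-\varrho_s>0$, and put $\ell(t)=\frac{\alpha}{1-\alpha}qt$. Then, as $t\to\infty$,*

$$\sum_{i\ge1}i\,\Big|c_i(t)-Q_i-\frac{m}{\ell(t)^2}F_*\Big(\frac{i}{\ell(t)}\Big)\Big|\longrightarrow0, \tag{1.3}$$

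$$c_1(t)-z_s\sim\frac{q}{1-\alpha}\,\ell(t)^{-\alpha}. \tag{1.4}$$

This covers, for example, every supercritical initial state made of monomers. For $\alpha=1/3$ the critical cluster size $(q/(c_1-z_s))^3$ is asymptotic to $4qt/27$, and with $\xi=y^{1/3}$,

$$F_*(y)=\text{const}\cdot(1-\xi)^{-11/3}(2+\xi)^{-7/3}e^{-1/(1-\xi)}.$$

These are the predictions of Lifshitz–Slyozov [LS] and Wagner [W].

### Previous results

For $\varrho<\varrho_s$, rates of convergence are known [JN, CL, CEL1, MP1]. Murray and Pego [MP2] showed that large clusters in the linearized subcritical problem are transported along characteristics.

For $\varrho>\varrho_s$, Ball, Carr and Penrose [BCP] proved that $c_i(t)\to Q_i$ for each $i$; see also [Sl]. Their result has no rate, and the survey [HY] lists the rate as open. Penrose [P2] formally derived the LSW transport equation for the excess mass. Velázquez [V] argued by formal asymptotics that (1.1) selects the profile $F_*$. Niethammer [N] and Schlichting [Sc] proved, under a tightness assumption, that rescaled solutions converge along subsequences to *some* solution of the LSW equation.

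That does not identify the long-time behaviour. The LSW equation has a continuum of self-similar solutions, and for a dense set of data it converges to none of them [NP]. The non-smooth self-similar solutions are globally stable within their own classes of data [CD1]. For the smooth one, the known results are local stability [NV] and a time-averaged global result [CN].

Selection by diffusion has been proved for the Carr–Penrose model, a simplified equation with linear drift [CDW, CD2]. The behaviour in Theorem 1 is described in [CD2] as expected but unproved.

### What is new

Theorem 1 gives the coarsening rate, its constant and the selection of the profile for the full nonlinear discrete system, with no smallness assumption. Its proof uses the following rigidity theorem for the LSW equation, which is also new. Here $w(x,t)$ is the number of particles larger than $x$.

**Theorem 2.** *Let $t_*\ge-\infty$ and $w:[0,\infty)\times(t_*,\infty)\to[0,\infty)$. Put $W=\int_x^\infty w$, $R=W/w$ and $L(t)=1/w(0,t)$. Assume:*

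- **(H1)** *Each $w(\cdot,t)$ is nonincreasing, right-continuous and log-concave, with integral $1$.*
- **(H2)** *$L$ is Lipschitz, and $L(t_*+)=0$ if $t_*$ is finite.*
- **(H3)** *The function $u(t)=w(0,t)/\int\alpha x^{\alpha-1}w\,dx$ is continuous, and $w$ is constant along solutions of $\dot x=u(t)x^\alpha-1$ in $x>0$.*
- **(H4)** *For each $\varepsilon>0$ there is $W_\varepsilon>0$ such that, for all $t$, $R(\cdot,t)$ is $\varepsilon$-Lipschitz on $\{0<W<W_\varepsilon\}$.*

*Then $t_*$ is finite and $w(x,t)=s^{-1}\int_{x/s}^\infty F_*$, where $s=\frac{\alpha}{1-\alpha}(t-t_*)$. Moreover $us^\alpha=1/(1-\alpha)$.*

Section 3 gives a crude algebraic rate and shows that eventually $c_1>z_s$. Sections 4–6 compare the excess mass with one reference solution of a linear birth–death equation, and prove discrete versions of (H1) and (H4) for it. Section 7 proves Theorem 2, and Section 8 concludes by compactness.

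Several tools come from earlier work:

- entropy–dissipation estimates [JN, N];
- maximum principles for tail sums [LM, CEL2, MP2];
- monotone likelihood ratios for birth–death chains [KM];
- log-concavity and the "beta function" $1+R_x$ [Co, CDW];
- rescaling by the largest particle [NP].

We give no rate in (1.3) and no bound on when the asymptotic regime begins, which can be very late [P1]. We do not treat coefficients $b_i=a_i(z_s+qi^{-\gamma})$ with $\gamma\ne\alpha$.

## 2. Preliminaries

Replacing $(c,t,q)$ by $(c/z_s,z_st,q/z_s)$, we may assume $z_s=1$. Write

$$u=c_1-1,\qquad \lambda_i=a_ic_1,\qquad b_i=a_i+q.$$

Then $\log Q_i\sim-\frac{q}{1-\alpha}i^{1-\alpha}$. Constants $C$, and those implied by $\lesssim$ and $\asymp$, may depend on the solution. We write $O(t^{-\infty})$ for a quantity that is $O(t^{-K})$ for every $K$.

We use the following facts from [BCP]. The solution is global and unique, conserves mass, is positive for $t>0$, and satisfies $u(t)\to0$. The relative entropy

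$$H(c)=\sum_i\big(c_i\log(c_i/Q_i)-c_i+Q_i\big)$$

satisfies $\dot H=-D$, where $D=\sum_iJ_i\log\big(\lambda_ic_i/(b_{i+1}c_{i+1})\big)$.

Exponential decay in $i$ persists at each finite time. Indeed, $\frac{d}{dt}\sum_{j\ge i}c_j\le\varrho(i-1)c_{i-1}$ for $i\ge2$. Induction on $i$ then bounds these tails by $Ce^{-\delta(t)(i-1)}$, where $\dot\delta=-\varrho(e^\delta-1)$.

**Lemma 2.1.** *Let $V_i\ge0$ be absolutely continuous and uniformly bounded on $[t_0,t_1]$. If $V_i(t_0)=0$ and $\dot V_i\le Ci^\alpha\sum_{|j-i|\le2}V_j$ a.e. for all $i$, then $V\equiv0$.*

*Proof.* Iterating $k$ times gives $V_i\le(5C(t_1-t_0))^k(i+2k)^{\alpha k}\sup V/k!$, which tends to $0$. ∎

Regard $c_1(t)$ as given. Consider the Markov chain on $\{2,3,\dots\}$ with up-rates $\lambda_i(t)$ and down-rates $b_i$, killed on reaching $1$. Its forward equation is $\dot h=\mathcal Ah$, where

$$(\mathcal Ah)_i=\mathbf 1_{i>2}\lambda_{i-1}h_{i-1}-(\lambda_i+b_i)h_i+b_{i+1}h_{i+1}.$$

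Let $U(t,s)$ be the solution operator and $\|\cdot\|$ the $\ell^1$ norm. Lemma 2.1 gives the comparison principle for bounded sub- and supersolutions. In particular, for the components $i\ge2$,

$$c(t)=U(t,t_0)c(t_0)+\int_{t_0}^tc_1(s)^2p^s(t)\,ds,\qquad p^s(t):=U(t,s)\mathbf 1_{\{2\}}. \tag{2.1}$$

## 3. A first rate, and the sign of the supersaturation

**Lemma 3.1.** *Let $\theta=\alpha/48$ and $S=\sum i^{2-\alpha}c_i$. For $t\ge1$,*

$$\sum_i|c_i-Q_i|\lesssim t^{-2\theta},\qquad S\lesssim t^{1-2\theta}.$$

*Proof.* Since $D\ge\sum J_i^2/(\lambda_ic_i+b_{i+1}c_{i+1})$, Cauchy–Schwarz gives

$$\sum|J_i|\lesssim\sqrt D,\qquad \sum i^{1-\alpha}|J_i|\lesssim\sqrt{DS}.$$

The second bound gives $|\dot S|\lesssim\sqrt{DS}$. As $D$ is integrable,

$$\sqrt{S(t)}\lesssim1+\int_1^t\sqrt D=o(\sqrt t). \tag{3.1}$$

Let $t$ be large and suppose $D$ is small. We have $D>0$, since no equilibrium has mass $\varrho$. Call $i$ *subcritical* if $ua_i\le q$, that is, $\lambda_i\le b_i$. Put $\hat c_i=Q_ic_1^i$ for subcritical $i$ and $\hat c_i=0$ otherwise.

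The differences $e_i=c_i-Q_ic_1^i$ satisfy $e_1=0$ and $b_{i+1}e_{i+1}=\lambda_ie_i-J_i$. Hence $b_i|e_i|\le\sum|J_j|$ for subcritical $i$. For the other $i$ we have $b_ic_i\le b_{i+1}c_{i+1}+J_i$, so $b_ic_i\le\sum|J_j|$. Thus

$$|c_i-\hat c_i|\lesssim\sqrt D\quad\text{for all }i.$$

For subcritical $i$ we have $c_1^i\le e^{qi^{1-\alpha}}$, so $Q_i\max(1,c_1^i)\le Ce^{-i^{1-\alpha}/C}$. For the other $i$ we have $1\le ua_i/q$. It follows that $\sum i|\hat c_i-Q_i|\lesssim|u|$ and $H(\hat c)\lesssim u^2$.

Let $n=\lceil D^{-1/12}\rceil$. As a function of $c_i$ on a bounded set, the $i$th summand of $H$ is $\frac12$-Hölder with constant $Ci$. It is also at most $Ci^{1-\alpha}c_i+Q_i$. Using the first bound for $i\le n$ and the second for $i>n$, we get

$$H\lesssim u^2+n^2D^{1/4}+n^{-\alpha}\lesssim u^2+D^{4\theta}.$$

To bound $u$, note that $\sum_{i>n}ic_i\ge m-C|u|-Cn^2\sqrt D\ge m/2$. Multiply

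$$J_i=(ua_i-q)c_i+b_ic_i-b_{i+1}c_{i+1}$$

by $i^{1-\alpha}$ and sum by parts over $i>n$. This gives

$$|u|\lesssim\sqrt{DS}+n^{-\alpha}+nc_{n+1}\lesssim\sqrt{DS}+n^{-\alpha}.$$

Therefore $H\lesssim DS+D^{4\theta}$. Since $H$ is bounded, this also holds when $D$ is not small.

By (3.1), $D\ge\min(H/t,\,H^{1/(4\theta)}/C)$ for large $t$. So $\dot H\le-H/t$ whenever $t^{4\theta}H$ is large, and hence $H\lesssim t^{-4\theta}$. The Csiszár–Kullback inequality gives the first claim. Cauchy–Schwarz on dyadic intervals in (3.1) gives the second. ∎

Put $N_n=\sum_{i>n}c_i$ and $A_n=\sum_{i>n}a_ic_i$. For large $t$ and $n\le t^\theta$, Lemma 3.1 gives $\sum_{i>n}ic_i\ge m/2$. With Hölder's inequality we obtain

$$\sum_{i\le n}i|c_i-Q_i|\lesssim t^{-\theta},\qquad A_n\gtrsim t^{2\theta-1},\qquad N_n\ge t^{-C}. \tag{3.2}$$

The next lemma says that $u$ follows $qN_n/A_n$.

**Lemma 3.2.** *Fix $\varepsilon\in(0,1]$. Let $T$ be large, $T'=(1+\varepsilon)T$, $n=\lfloor T^\theta\rfloor$ and $0\le\zeta\le q/(2a_n)$. Take suprema and infima over $[T,T']$.*

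*(a) If $\zeta\le\inf qN_n/A_n$, then $u(T')\ge\zeta-O(T^{-\infty})$.*

*(b) If $\zeta\ge\sup qN_n/A_n$, then $u(T')\le\zeta+Cn^3\sup c_{n+1}/\inf A_n+O(T^{-\infty})$.*

*Proof.* Put $E_i=Q_i(1+\zeta)^i$ and $d_i=c_i-E_i$. Then $d_1=u-\zeta$, and $E_i\le Ce^{-i^{1-\alpha}/C}$ for $i\le n+1$. We have

$$J_i=\lambda_id_i-b_{i+1}d_{i+1}+a_iE_id_1,\qquad \sum_{i>n}J_i=uA_n-qN_n+b_{n+1}c_{n+1}.$$

So $d=(d_1,\dots,d_n)$ solves

$$\dot d_i=(\mathcal Bd)_i+\mathbf 1_{i=1}(qN_n-uA_n-b_{n+1}E_{n+1})+\mathbf 1_{i=n}b_{n+1}d_{n+1}.$$

Here $\mathcal Bd$ is the right side of (1.1), formed from $J_1,\dots,J_n$ only, with $d_{n+1}$ replaced by $0$. The matrix $\mathcal B$ has three properties:

- Its off-diagonal entries are nonnegative, because $a_iE_i$ is nonincreasing for $i\le n$.
- $\mathcal B_{11}\ge-C$, and $\mathcal B_{1i}\ge q-ua_i\ge q/2$ for $2\le i\le n$.
- $\sum_ii(\mathcal Bd)_i=-(n+1)(\lambda_nd_n+a_nE_nd_1)$ for every vector $d$, so $\sum_ii\mathcal B_{ij}\le0$ for each $j$.

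Take the sign $-$ in case (a) and $+$ in case (b). Set

$$Z=(1-\eta)(d_1)_\pm+\sum_{i=2}^ni(d_i)_\pm,$$

where $\eta\le\frac12$ is a small constant times $\inf A_n$. When $\pm d_1>0$, the hypothesis gives $\pm(qN_n-uA_n)\le-A_n(d_1)_\pm$. Hence

$$\dot Z\le-\frac{\eta q}{2}\sum_{i=2}^n(d_i)_\pm+\Big(C\eta-\frac{A_n}2\Big)(d_1)_\pm+Cn^2\big(E_{n+1}+(d_{n+1})_\pm\big).$$

The first two terms are together at most $-\eta Z/(Cn)$. By (3.2), $\eta T/n\gtrsim T^\theta$. Also $Z(T)\le C$, $(d_{n+1})_-\le E_{n+1}=O(T^{-\infty})$ and $(d_{n+1})_+\le c_{n+1}$. Gronwall's inequality finishes the proof. ∎

By (3.2), part (a) applies with $\zeta=T^{-K}$ for a large $K$. We may therefore fix $T_0\ge1$ such that

$$0\le u(t)\le1\qquad\text{for all }t\ge T_0. \tag{3.3}$$

## 4. A reference solution

Choose $\vartheta\in[\frac12,1)$ with $c_i(T_0)\lesssim\vartheta^{2i}$. For $t\ge T_0$ let $f(t)=U(t,T_0)(\vartheta^i)_{i\ge2}$, and set $f_1=0$. Define

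$$w_i=\sum_{j\ge i}f_j,\quad W_i=\sum_{j\ge i}w_j,\quad N=w_2,\quad M=W_2,\quad r_i=\frac{w_i}{f_i},\quad g_i=r_{i-1}-r_i,$$

with $r_1=g_2=+\infty$. Thus $N$ is the number of clusters and $M=\sum(i-1)f_i$.

Write

$$a_j'=a_j-a_{j-1},\qquad \delta_j=a'_j-a'_{j+1},\qquad \delta'_j=\delta_j-\delta_{j+1}.$$

We have $a'_j=C_\alpha\int_0^\infty e^{-j\xi}(e^\xi-1)\xi^{-1-\alpha}d\xi$. So all three sequences are positive and strictly decreasing, and Cauchy–Schwarz gives

$$\delta_j^2\le a'_j\delta'_j. \tag{4.1}$$

**Lemma 4.1.** *For $t\ge T_0$ and $i\ge2$, we have $2\le r_i\le Ce^{Ct}$ and $g_i\ge0$. Moreover, $\min(g_i,1)$ is nonincreasing in $i$.*

*Proof.* **Bounds on $r$.** For $i\ge2$,

$$\dot w_i=\lambda_{i-1}(w_{i-1}-w_i)+b_i(w_{i+1}-w_i). \tag{4.2}$$

By (3.3),

$$\dot w_i-(\mathcal Aw)_i=(1+u)a'_iw_i-a'_{i+1}w_{i+1}+\mathbf 1_{i=2}\lambda_1w_2\in[0,Cw_i].$$

Comparing $w$ with multiples of $f$, we see that $\inf_ir_i$ is nondecreasing in $t$ and that $\sup_{i\ge2}r_i$ grows at most exponentially. Initially $r_i=1/(1-\vartheta)\ge2$.

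**The equation for $r$.** Since $f_{i-1}/f_i=r_i/(r_{i-1}-1)$,

$$\dot r_i=\Psi_i(r):=\lambda_ir_i+b_i(r_i-1)-r_i(r_i-1)\Big(\frac{\lambda_{i-1}}{r_{i-1}-1}+\frac{b_{i+1}}{r_{i+1}}\Big).$$

The function $\Psi_i$ is increasing in $r_{i\pm1}$. It is Lipschitz with constant $O(i^\alpha)$ on bounded sets where the denominators are at least $1$.

Let $\bar r_j$ be affine in $j$ with slope $-g$, where $0\le g\le1$. Wherever the denominators are positive,

$$\bar\Psi_j:=\Psi_j(\bar r)=(1+u)(\bar r_ja'_j+ga_{j-1})-(\bar r_j-1)a'_{j+1}-gb_{j+1}+g(1-g)\Big(\frac{\lambda_{j-1}}{\bar r_{j-1}-1}+\frac{b_{j+1}}{\bar r_{j+1}}\Big).$$

If $g\in\{0,1\}$, this gives

$$\bar\Psi_j-\bar\Psi_{j+1}=(1+u)(\bar r_j-g)\delta_j-(\bar r_j-1)\delta_{j+1}>0. \tag{4.3}$$

Let $\Delta$ be the centred second difference. We claim that for all $g\in[0,1]$ and $i\ge3$,

$$\Delta\bar\Psi_i\ge0. \tag{4.4}$$

The terms without the factor $g(1-g)$ contribute

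$$(1+u)(\bar r_i\delta'_{i-1}+g\delta_i)-(\bar r_i-1)\delta'_i-g\delta_i\ge(1+u)\delta'_{i-1}.$$

For any positive affine sequence $x_j$ of slope $-g$, convexity of $1/x$ and (4.1) give

$$g\,\Delta(a/x)_j\ge-\delta_j\frac g{x_j}+a'_j\frac{g^2}{x_j^2}\ge-\frac{\delta_j^2}{4a'_j}\ge-\frac{\delta'_j}4.$$

Also $\Delta(q/x)\ge0$. So the remaining terms contribute at least $-\frac14(1+u)\delta'_{i-1}-\frac14\delta'_{i+1}$. This proves (4.4).

**Positivity of $g$.** Let $V_i=(g_i)_-$. Where $V_i>0$, compare $r$ with the constant sequence $\bar r\equiv r_i$. We have

$$r_{i-1}=r_i-V_i,\qquad r_{i-2}\ge r_i-V_i-V_{i-1},\qquad r_{i+1}\le r_i+V_{i+1}.$$

By (4.3), $\dot V_i\le Ci^\alpha(V_{i-1}+V_i+V_{i+1})$ on bounded time intervals. Lemma 2.1 gives $g_i\ge0$.

For $t\ge t_1$ we now have $\sum_{i>K}g_i(t)\le r_K(t)-\inf_ir_i(t_1)$. This yields:

> **(T)** For each $t_1$ and $\varepsilon>0$ there are $K$ and $t_2>t_1$ such that $g_i<\varepsilon$ on $[t_1,t_2]$ for all $i>K$.

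**Monotonicity of $\min(g,1)$.** This is a closed condition and it holds at $T_0$. So it suffices to assume it at a time $t_1$ and extend it for a short time.

Let $i_0\ge3$ be the first index with $g_{i_0}(t_1)<1$. By (T), $g_i<1$ for all $i\ge i_0$ for a short time. If $3\le i\le i_0-2$ and $g_i(t_1)=1$, then $g_{i\pm1}(t_1)\ge1$, so $\dot g_i(t_1)>0$ by (4.3). Hence $g_i\ge1$ for all $i\le i_0-2$ for a short time.

On this short interval put $V_i=(g_{i+1}-g_i)_+$ for $i\ge i_0-1$, and $V_i=0$ otherwise. If $V_i>0$, then $g_i<1$. Let $\bar r$ be the affine sequence agreeing with $r$ at $i-1$ and $i$. Then

$$r_{i-2}\ge\bar r_{i-2}-V_{i-1},\qquad r_{i+1}=\bar r_{i+1}-V_i,\qquad r_{i+2}\ge\bar r_{i+2}-2V_i-V_{i+1}.$$

By (4.4), $\dot V_i=-\Delta\dot r_i\le Ci^\alpha(V_{i-1}+V_i+V_{i+1})$. Lemma 2.1 gives $V\equiv0$. ∎

For $i\ge2$ put

$$R_i=\frac{W_i}{w_i},\qquad \sigma_i=\frac{w_i}{w_{i+1}}=\frac{r_i}{r_i-1},\qquad \gamma_i=R_i-R_{i+1},\qquad \beta_i=1-\gamma_i.$$

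By Lemma 4.1, $\sigma_i\in(1,2]$ is nondecreasing in $i$. So $w$ is log-concave and $R_i\ge2$. Direct computation and summation by parts give

$$\beta_i=(\sigma_i-1)(R_i-1)=\frac{R_i-1}{r_i-1},\qquad \frac{\gamma_i}{\beta_i}=\frac{\sum_{j>i}g_jw_j}{\sum_{j>i}w_j}. \tag{4.5}$$

Hence $0\le\gamma_i<1$ and $R_i\le r_i$. Since $R_2=M/N$ and $R_2-i\le R_i\le R_2$,

$$W_{i+2}\le Me^{-iN/M},\qquad f_i\le\frac{2N^2}{M}\quad\text{for }i\le\frac{M}{2N}. \tag{4.6}$$

## 5. The excess mass follows the reference solution

**Lemma 5.1.** *We have $N(t)\lesssim\|U(t,T_0)c(T_0)\|$, and both quantities tend to $0$.*

*Proof.* Fix $t$. Let $\Pi_j(s)$ be the probability that the chain started at $j$ at time $s$ is alive at time $t$. Put $G_1=0$, $G_2=1$ and $G_{j+1}=(1+K/a_j)G_j$ for $j\ge2$. By the backward equation, $y_j=\Pi_j/G_j$ satisfies

$$-\partial_sy_j=\lambda_j\frac{G_{j+1}}{G_j}(y_{j+1}-y_j)+b_j\frac{G_{j-1}}{G_j}(y_{j-1}-y_j)+(c_1K-\mu_j)y_j,$$

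where $\mu_2=b_2$ and $\mu_j=Kb_j/(a_{j-1}+K)$ for $j\ge3$.

For large $K$, the sequence $\mu_j$ is nondecreasing. At $j=2$ this follows from $b_3>b_2$. For $j\ge3$ it is equivalent to $a_{j-1}+K\ge b_ja'_j/a'_{j+1}$, and the right side is $a_{j-1}+O(1)$.

At $s=t$, $y_j$ is decreasing in $j$. Lemma 2.1, applied to $(y_{j+1}-y_j)_+$ in reversed time, shows that it stays nonincreasing. Thus $\Pi_j\le e^{Cj^{1-\alpha}}\Pi_2$, and

$$N(t)=\sum_j\vartheta^j\Pi_j(T_0)\lesssim c_2(T_0)\Pi_2(T_0)\le\|U(t,T_0)c(T_0)\|.$$

Let $h=U(t,T_0)c(T_0)$, so that $h\le c$. For any $n$ we have $\sum_{i>n}h_i\le\varrho/n$. A cluster of size at most $n$ dies within unit time with probability at least $1/C_n$. So $\sum_{i\le n}h_i\le C_n(\|h(t)\|-\|h(t+1)\|)\to0$. Hence $\|h\|\to0$. ∎

**Lemma 5.2.** *Let $h(t)=U(t,s)h(s)\ge0$ with $s\ge T_0$. Suppose $\phi_i=h_i/f_i$ is nonincreasing in $i$ at time $s$. Then it remains so, and $\phi_2(t)$ and $\|h(t)\|/N(t)$ decrease to a common limit $k$. Moreover,*

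$$\|h-kf\|=o(N),\qquad \sum_{j\ge i}h_j\le\frac{\|h\|}{N}w_i.$$

*Proof.* The ratio $\phi$ is bounded, by comparison, and solves

$$\dot\phi_i=\lambda_{i-1}\frac{f_{i-1}}{f_i}(\phi_{i-1}-\phi_i)+b_{i+1}\frac{f_{i+1}}{f_i}(\phi_{i+1}-\phi_i).$$

By Lemma 4.1 the coefficients are $O(i^\alpha)$, locally uniformly in time. So Lemma 2.1 preserves monotonicity in $i$. This gives the tail bound and $\dot\phi_2\le0$.

Since $\dot N=-b_2f_2$, $\frac d{dt}\|h\|=-b_2h_2$ and $N\to0$, we have $\|h(t)\|=\int_t^\infty\phi_2\,(-dN)$. Thus $\|h\|/N$ decreases to $k=\lim\phi_2$. Finally, $\|\phi_2f-h\|=\phi_2N-\|h\|=o(N)$. ∎

Next we show that late nucleation is rare. Start the chain at $2$ at a large time $s$. Let $n=\lfloor s^{\theta/2}\rfloor$ and $\xi=q/(8a_n)$. By Lemma 3.1, $\lambda_ie^\xi-b_i\le-q/2$ for $i\le n$ at all later times. So, with $X_t$ the position of the chain, $\exp(\xi X_t+q\xi(t-s)/4)$ is a supermartingale until $X$ leaves $[2,n]$. Consequently, for all $s\ge T_0$,

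$$\mathbb P\big(X\text{ ever exceeds }s^{\theta/2},\text{ or is alive at time }2s\big)\le\pi(s):=Ce^{-s^{1/C}}. \tag{5.1}$$

For $t\ge4T_0$, split (2.1) into old and young clusters:

$$c=c^{o}+c^{y},\qquad c^o(t)=U(t,T_0)c(T_0)+\int_{T_0}^{t/4}c_1(s)^2p^s(t)\,ds.$$

By (5.1),

$$\sum_{i>t^{\theta/2}}c_i^y(t)=O(t^{-\infty}). \tag{5.2}$$

**Proposition 5.3.** *There is $k>0$ such that*

$$M(t)\to\frac mk,\qquad \sum_ii|c_i-Q_i-kf_i|\to0,\qquad \sum_{i>t^{\theta/2}}|c_i-kf_i|=o(N).$$

*Proof.* Lemma 5.2 applies to each $p^s$. With (5.1) it gives $\|c^o(t)\|\le\Gamma(t)N(t)$, where

$$\Gamma(t)=C+C\int_{T_0}^{t/4}\frac{\pi(s)}{N(4s)}\,ds.$$

By (3.2) and (5.2), $\|c^o(t)\|\ge t^{-C}$ for large $t$. Hence $1/N\le t^C\Gamma$, and so $\dot\Gamma\le Ct^C\pi(t/4)\Gamma$. It follows that $\Gamma$ is bounded and $N\gtrsim t^{-C}$.

The ratio $c_i(T_0)/f_i(T_0)$ is summable, so it is a difference of two bounded, nonnegative, nonincreasing sequences. Lemma 5.2 and dominated convergence in $s$ now give a constant $k$ with

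$$\|c^o-kf\|=o(N),\qquad \sum_{j\ge i}c_j^o\lesssim w_i.$$

Lemma 5.1 shows that $k>0$. Together with (5.2), this proves the last assertion. By (4.6), we also get

$$\sum_i(i-1)|c^o_i-kf_i|\le\sum_{j\ge2}\min\big(o(N),Cw_j\big)=o(M). \tag{5.3}$$

Finally we claim that $\sum_ii|c_i-Q_i-c_i^o|\to0$, where $c_1^o=0$. For $i>t^\theta$, use (5.2), the bound on $S$ and Hölder's inequality. For $i\le t^\theta$, use (3.2) and

$$c_i^o\le|c_i-Q_i|+\min(Q_i,CN).$$

Hence $\sum(i-1)c_i^o\to m$. By (5.3), $(k+o(1))M\to m$. The first two assertions follow. ∎

From now on we multiply $f$ by a constant so that **$M(t)\to1$ and $k=m$**. In particular, $M\asymp1$ on $[T_0,\infty)$.

## 6. The tail is uniformly flat

The next estimate is the selection mechanism. It excludes all the non-smooth self-similar solutions.

**Proposition 6.1.** *For each $\varepsilon\in(0,1)$ there is $K$ such that*

$$\gamma_i(t)\le\varepsilon+KW_i(t)^{\varepsilon/5}\qquad\text{for all }i\ge2,\ t\ge T_0.$$

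*Proof.* Put $\eta=\varepsilon/5$, $Y_i=KW_i^\eta$ and $\bar a_i=W_i^{-1}\sum_{j\ge i}a'_jw_j$. For $j>i$ we have $a'_j\ge a'_i-(j-i)\delta_i$. Also $\sum_{j>i}(j-i)w_j=\sum_{j>i}W_j\le R_iW_{i+1}$. Hence

$$\bar a_i\ge\bar a_{i+1}\ge a'_i-\delta_iR_i. \tag{6.1}$$

**Differential inequalities.** Summing (4.2) gives

$$\dot W_i=\lambda_{i-1}w_{i-1}-b_iw_i+a'_iw_i+u\bar a_iW_i.$$

So for $i\ge3$,

$$\dot R_i=\lambda_{i-1}\sigma_{i-1}\gamma_{i-1}-b_i\gamma_i/\sigma_i+a'_i+u\bar a_iR_i.$$

Define

$$(\mathcal M\phi)_i=\lambda_{i-1}\sigma_{i-1}(\phi_{i-1}-\phi_i)+\frac{b_{i+1}}{\sigma_{i+1}}(\phi_{i+1}-\phi_i).$$

Taking differences, we find

$$(\partial_t-\mathcal M)\gamma_i=\gamma_i\Big[\lambda_{i-1}\sigma_{i-1}-\lambda_i\sigma_i+\frac{b_{i+1}}{\sigma_{i+1}}-\frac{b_i}{\sigma_i}\Big]+\delta_i+u(a'_i-\beta_i\bar a_{i+1}).$$

Since $\sigma$ is nondecreasing with values in $(1,2]$, the bracket is at most $-ua'_i-\frac14b_i(\sigma_{i+1}-\sigma_i)$. With (6.1),

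$$(\partial_t-\mathcal M)\gamma_i\le-\tfrac14\gamma_ib_i(\sigma_{i+1}-\sigma_i)+\delta_i+u\delta_iR_i. \tag{6.2}$$

Next,

$$(\partial_t-\mathcal M)W_i=-\lambda_{i-1}w_{i-1}(\sigma_{i-1}-1)-\Big(b_i-\frac{b_{i+1}}{\sigma_{i+1}}\Big)w_i+a'_iw_i+u\bar a_iW_i.$$

Use $\lambda_{i-1}\le2b_i$, $w_{i-1}\le2w_i$, (6.1) and the concavity of $W\mapsto W^\eta$. This gives

$$(\partial_t-\mathcal M)Y_i\ge\eta Y_i\Big[-5b_i\frac{\sigma_{i+1}-1}{R_i}+\frac{a'_i}{R_i}+u(a'_i-\delta_iR_i)\Big]. \tag{6.3}$$

**Touching points.** Suppose that at some time $\gamma\le\varepsilon+Y$ everywhere, with equality at $i$. Then $Y_i<1$, so $i\ge3$ if $K$ is large.

As $Y$ decreases in $i$, we have $\beta_{i+1}\ge\beta_i$. By (4.5),

$$\sigma_{i+1}-\sigma_i\ge\beta_{i+1}\Big(\frac1{R_{i+1}-1}-\frac1{R_i-1}\Big)\ge(\sigma_{i+1}-1)\frac{\gamma_i}{R_i}.$$

Also $\gamma_i^2/4\ge\varepsilon Y_i=5\eta Y_i$. So the first term of (6.2) absorbs the first term of (6.3). Put $\xi=\delta_iR_i/a'_i$, and note that $\xi\le CR_i/i$. Since $\mathcal M(\gamma-Y)_i\le0$,

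$$\partial_t(\gamma_i-Y_i)\le\frac{a'_i}{R_i}(\xi-\eta Y_i)+ua'_i(2\xi-\eta Y_i). \tag{6.4}$$

We now bound $R_i/i$, using the monotonicity in Lemma 4.1. Since $\gamma_i>\varepsilon$, the average in (4.5) exceeds $\varepsilon$, so $g_l>\varepsilon$ for some $l>i$. Hence $g_j\ge\varepsilon$ for all $j\le l$. Applying (4.5) again gives $\gamma_j\ge\varepsilon/2$ for $2\le j\le i$.

Thus $R_j\ge R_i+\varepsilon(i-j)/2$, and

$$\log\frac M{W_i}\le\sum_{j=2}^{i-1}\frac2{R_j}\le\frac4\varepsilon\log\Big(1+\frac i{R_i}\Big).$$

It follows that $1+i/R_i\ge(M/W_i)^\eta\ge K/(CY_i)$. For large $K$ this gives $\xi\le CY_i/K<\eta Y_i/2$. So the right side of (6.4) is strictly negative.

**Continuation.** The asserted inequality holds at $T_0$, where $\gamma=0$, and it is a closed condition. Suppose it holds at $t_1$. By (T) and (4.5), it persists for a short time for all sufficiently large $i$. For the finitely many other indices it persists by continuity or by (6.4). ∎

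## 7. Proof of Theorem 2

This section is independent of the preceding ones, and letters denote continuum quantities. Write $v=ux^\alpha-1$. Since $v\le-\frac12$ near $x=0$, characteristics continue backward to time $t_*$, and $\int v_x\,dt$ is locally bounded along them. In particular, $L$ is nondecreasing.

### Step 1. Coarsening rates

By log-concavity $R$ is nonincreasing, so $R\le L$. Hence

$$W\le e^{-x/L},\qquad Lw\le e^{1-x/L},\qquad \int_x^\infty(x'-x)w\,dx'\le LW.$$

Jensen's inequality gives $\int_x^\infty x'^{\alpha-1}w\,dx'\ge W(x+L)^{\alpha-1}$. Together with $w\le1/L$ and $\int w=1$, this gives $L^{-\alpha}\le u\le L^{-\alpha}/\alpha$.

The function $\beta=1+R_x=d\log w/d\log W$ lies in $[0,1]$. By (H4) it tends to $1$ uniformly as $W\to0$. Therefore

$$W\le Lw\le C_0\sqrt W. \tag{7.1}$$

In particular, $w(\cdot,t)$ is continuous. Along a characteristic in the support,

$$\frac d{dt}\log W=\frac1W\int_x^\infty v_xw\,dx'\ge\frac\alpha L\Big(1+\log\frac1W\Big)^{\alpha-1}.$$

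Follow the characteristic on which $C_0\sqrt W=\frac12$ at time $t$. It carries a value $w\le1/(2L(t))$. Since $W\le1$, within time $CL(t)$ either $L$ has doubled or this characteristic has reached $0$. In the second case $L$ has also doubled. So

$$L(t+CL(t))\ge2L(t).$$

It follows that $L(t-CL(t))\le L(t)/2$ whenever $t-CL(t)>t_*$. Iterating gives $t_*\ge t-2CL(t)$. So $t_*$ is finite, and we set $t_*=0$. With (H2),

$$L\asymp t,\qquad u\asymp t^{-\alpha}.$$

### Step 2. Lagrangian labels

The function $w(\cdot,t)$ is strictly decreasing on its support. Otherwise, at an earlier time it would be constant on an interval at a positive level below its maximum, contradicting log-concavity.

Label the characteristics by $\psi=-\log w$. From now on, time derivatives are taken at fixed $\psi$. Put $\omega=\psi-\log L(t)>0$. Then $x(\psi,t)$ is concave and increasing in $\psi$, and

$$\tfrac12L\min(\omega,1)\le x\le L(1+\omega). \tag{7.2}$$

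For the lower bound, let $x_1$ be the point with $\omega=1$. Log-concavity gives $1=\int w\le(1+e^{-1})x_1/L$, and concavity of $x$ in $\psi$ does the rest.

Fix $\psi$ and let $t\to0$. Then $x\to0$ and $W\to0$. Integrating $\partial_tx^{1-\alpha}\le u$ gives $x\le Ct$. So the endpoint $s(t)$ of the support is a characteristic, with $s\asymp t$. Put $y=x/s$.

Let $r=x_\psi=R/\beta$, defined at first as a right derivative. Then $\partial_t\log r=v_x$. We also have $\partial_\psi\log R=1-1/\beta$, so (H4) gives $r(\psi,t)/r(\psi',t)\to1$ as $t\to0$. Hence

$$\log\frac{r(\psi,t)}{r(\psi',t)}=\int_\psi^{\psi'}g,\qquad g(\psi,t):=\int_0^tr\,|v_{xx}|\,dt'.$$

The integrand $r|v_{xx}|$ decreases in $\psi$. So $g$ is finite and nonincreasing in $\psi$, and $g(\psi,t)\to0$ as $t\to0$. It follows that $r$ is continuous, then that $g$ is continuous, and that $g=-r_\psi/r=-r_x$.

### Step 3. The tip

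Put $k=(s-x)/r$. Near the tip, $r\le2R\le2(s-x)$. Thus $r=\int_x^sg\,dx'$, and $1/k\le g$. In particular, $1/k\to0$ as $t\to0$.

By Taylor's formula, $\partial_t(1/k)=\frac12r|v_{xx}(x')|$ for some $x'\in(x,s)$. Comparing with $\partial_tg=r|v_{xx}(x)|$, we obtain

$$2\le gk\le2\sup_{t'\le t}y(\psi,t')^{\alpha-2}. \tag{7.3}$$

Since $k_\psi=gk-1\ge1$, we have $k\ge\omega$. At $\omega=1$, (7.1) gives $r\ge R\gtrsim L$. Hence $k\asymp1$ and $1-y=kr/s\asymp1$ there.

Note that $\omega$ increases backward in time along a characteristic. For $\omega\ge1$, (7.2) and (7.3) therefore give $k_\psi\le C$, so $k\le C\omega$. Since $\partial_\psi\log(1-y)=-1/k$, we get $1-y\le\omega^{-1/C}$.

Inserting this in (7.3) gives $gk-2\le C\omega^{-1/C}$ for $\omega\ge1$. Finally, $\partial_\psi\log((1-y)k)=(gk-2)/k$ is nonnegative, and is at most $C\omega^{-1-1/C}$ for $\omega\ge1$. We conclude that, everywhere,

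$$k\ge\omega,\qquad (1-y)k\le C. \tag{7.4}$$

### Step 4. A monotone quantity

We have $1/(us^\alpha)=\int_0^\infty y^\alpha e^{-\omega}d\omega$. This is bounded away from $0$ and $1$, because $y$ is so at $\omega=1$. Thus $\dot s=us^\alpha-1\asymp1$.

Use $\tau=\log s\in\mathbb R$ as time, and put $\kappa=us^\alpha/(us^\alpha-1)$. Then $\kappa-1\asymp1$ and

$$\partial_\tau y=\frac v{\dot s}-y=-P_\kappa(y),\qquad P_\kappa(y):=\kappa(1-y^\alpha)-(1-y).$$

Let $\bar\kappa=\max(\sup_\tau\kappa,1/\alpha)$ and $P=P_{\bar\kappa}$, which is positive on $[0,1)$. Define

$$\Phi=\frac{P(y)}{y_\psi}=\frac{P(y)\,k}{1-y}.$$

A direct computation gives

$$\partial_\tau\log\Phi=-(\bar\kappa-\kappa)\frac{B(y)}{P(y)},\qquad B(y):=\alpha(1-y)y^{\alpha-1}-(1-y^\alpha)>0. \tag{7.5}$$

**The ratio $B/P$ is decreasing.** We have $P=\alpha\bar\kappa P_*+(\alpha\bar\kappa-1)(1-y)$ and $B'=-\alpha(1-\alpha)(1-y)y^{\alpha-2}$. Therefore

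$$\frac{P'}{B'}=\bar\kappa\int_0^1\Big(1+\xi\,\frac{1-y}y\Big)^{\alpha-2}d\xi+\frac{(\alpha\bar\kappa-1)\,y^{2-\alpha}}{\alpha(1-\alpha)(1-y)},$$

which is increasing in $y$. Since $P(1)=B(1)=0$, the ratio $P/B$ is the average of $P'/B'$ over $[y,1]$ with weight $-B'$. So it is increasing too. If $\bar\kappa=1/\alpha$, we also get $B/P\ge\alpha$.

**The function $\Phi$ is nondecreasing in $\psi$.** For $\psi'>\psi$, the ratio $\Phi(\psi',\tau)/\Phi(\psi,\tau)$ is nondecreasing in $\tau$, by (7.5). It tends to $1$ as $\tau\to-\infty$, because

$$\partial_\psi\log\Phi=g+\frac{(1-y)P'(y)}{P(y)}\cdot\frac1k\longrightarrow0$$

locally uniformly in $\psi$. So the ratio is at least $1$.

### Step 5. We have $\bar\kappa=1/\alpha$

Let

$$I=\int_0^s\Phi w\,dx=s\int_{\log L}^\infty P(y)e^{-\psi}d\psi.$$

Since $\int xe^{-\psi}d\psi=1$ and $\int ve^{-\psi}d\psi=0$, we have $s\int P_\kappa(y)e^{-\psi}d\psi=1$. Hence

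$$I-1=(\bar\kappa-\kappa)\frac{s}{\kappa L}\asymp\bar\kappa-\kappa. \tag{7.6}$$

The function $I$ is locally absolutely continuous. Indeed, $\log L$ is locally Lipschitz, and $\partial_t(sP(y))=O(y^{\alpha-1})$ is integrable against $e^{-\psi}d\psi$, by (7.2). Almost everywhere, $\frac d{dt}\log L=1/r|_{x=0}$. The definition of $u$ says that $\int v_xw\,dx=w(0,t)$. Differentiating therefore gives

$$\frac{dI}{dt}=\int_0^s(\partial_t\Phi)\,w\,dx+\int_0^sv_x\,\big(\Phi-\Phi|_{x=0}\big)\,w\,dx.$$

By (7.5), (7.2) and $B\le y^{\alpha-1}$,

$$-\int_0^s(\partial_\tau\Phi)\,w\,dx=(\bar\kappa-\kappa)\,s\int B(y)e^{-\psi}d\psi\le C(I-1).$$

Also $sv_x\ge\alpha$, and $\Phi\ge\Phi|_{x=0}$ by Step 4. So

$$\frac{dI}{d\tau}\ge-C(I-1)+\frac1C\int_0^s\big(\Phi-\Phi|_{x=0}\big)\,w\,dx. \tag{7.7}$$

Suppose $\bar\kappa>1/\alpha$. Then $P\gtrsim1-y$, so $\Phi\gtrsim k\ge\omega$. On the other hand, $\Phi|_{x=0}\le\Phi|_{\omega=1}\le C$. By (7.1), $W\gtrsim e^{-2\omega}$. So the integral in (7.7) has a positive lower bound independent of $\tau$.

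Integrating (7.7) over $[\tau-1,\tau]$ gives $I-1\gtrsim1$ for every $\tau$. By (7.6), this contradicts $\bar\kappa=\sup\kappa$.

### Step 6. Rigidity

Now $P=P_*\le C(1-y)^2$, so $\Phi$ is bounded, by (7.4). By Step 4, as $\tau\to-\infty$, $\Phi(\psi,\tau)$ increases to a finite limit $\Phi_\infty$ that does not depend on $\psi$. Since $B/P\ge\alpha$, (7.5) gives

$$\int_{-\infty}^0(\bar\kappa-\kappa)\,d\tau<\infty. \tag{7.8}$$

For small $\varepsilon$, the region $y\ge\varepsilon$ is invariant backward in time, because $\kappa-1\gtrsim1$. By (7.5) and (7.8), $\Phi\to\Phi_\infty$ uniformly on that region as $\tau\to-\infty$. Its complement has $w\,dx$-measure at most $C\varepsilon$. Hence $I\to\Phi_\infty$.

By (7.6) and (7.8), $\Phi_\infty=1$. Thus $\Phi\le1$ everywhere, while its average $I$ is at least $1$. So $\Phi\equiv1$ and $\kappa\equiv1/\alpha$. This means that

$$\psi_y=\frac1{P_*(y)},\qquad us^\alpha=\frac1{1-\alpha},\qquad \dot s=\frac\alpha{1-\alpha}.$$

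The condition $\int w=1$ fixes the normalization, and Theorem 2 is proved. ∎

## 8. Proof of Theorem 1

We return to the reference solution $f$. Put $\Lambda=1/N$. Then $\Lambda\to\infty$, and since $r_2\ge R_2$,

$$0\le\dot\Lambda=b_2f_2/N^2\le b_2/M\le C.$$

**Compactness.** Let $t_j\to\infty$ and $\Lambda_j=\Lambda(t_j)$. Evaluating the original quantities at time $t_j+\Lambda_jt/q$, define

$$\nu^j_t=\Lambda_j\sum_if_i\,\delta_{i/\Lambda_j},\qquad L^j(t)=\frac{\Lambda}{\Lambda_j},\qquad u^j(t)=\frac{\Lambda_j^\alpha u}{q},\qquad A^j(t)=\int x^\alpha\,d\nu_t^j.$$

Here $\delta_x$ is a Dirac mass, and $\Lambda$ is extended by a constant before $T_0$.

Along a subsequence, $L^j$ converges locally uniformly to a nondecreasing Lipschitz function $L$ with $L(0)=1$. Let $(t_*,\infty)=\{L>0\}$. We work on compact subintervals of $(t_*,\infty)$, on which the original time tends to infinity.

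By (4.6), the measures $\nu^j_t$ have uniform exponential tails and satisfy $\nu^j_t([0,\varepsilon])\le C\varepsilon$. Their first moments tend to $1$, and $A^j\asymp1$.

The identity $\dot M=\sum(ua_i-q)f_i$, together with $M\to1$, gives

$$\int_{t'}^{t''}u^jA^j\,dt=\int_{t'}^{t''}\frac{dt}{L^j}+o(1), \tag{8.1}$$

uniformly in $t'$ and $t''$. For $\varphi\in C_c^2(0,\infty)$, Taylor expansion gives

$$\frac d{dt}\int\varphi\,d\nu_t^j=\int(u^jx^\alpha-1)\varphi'\,d\nu_t^j+O(\Lambda_j^{\alpha-1}). \tag{8.2}$$

Since $u^j\ge0$, these two identities give asymptotic equicontinuity in $t$. Along a further subsequence, $\nu_t^j$ converges narrowly, locally uniformly in $t$, to a continuous family $\nu_t$ of measures on $(0,\infty)$. Moments converge as well. In particular, $A^j\to A=\int x^\alpha d\nu_t$.

By (8.1), the measures $u^j\,dt$ converge weakly to $dt/(LA)$. So we may pass to the limit in (8.2). The limit $\nu_t$ solves the continuity equation with velocity $x^\alpha/(LA)-1$, which is smooth in $x>0$. It is therefore transported by the characteristics.

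Thus $w(x,t)=\nu_t((x,\infty))$ satisfies (H2) and (H3). The rescaled $w_i$, $W_i$ and $R_i$ converge in the interior of its support. So Lemma 4.1 gives (H1), and Proposition 6.1 gives (H4).

**Proof of (1.3).** Theorem 2 and the condition $L(0)=1$ determine the limit uniquely. In particular,

$$L(t)=1+\mu t,\qquad \mu=\frac{\alpha}{(1-\alpha)\int F_*}.$$

Since the sequence $t_j$ was arbitrary,

$$\Lambda(t+h\Lambda(t))-\Lambda(t)=(\mu qh+o(1))\Lambda(t)\quad\text{uniformly for }h\in[0,1].$$

Iterating the map $t\mapsto t+\Lambda(t)$ gives $\Lambda(t)\sim\mu qt$. Consequently, with $\ell=\ell(t)$,

$$\ell\,w_{\lceil\ell y\rceil}(t)\to\int_y^\infty F_*\qquad(y>0).$$

The sequence $\log w_i$ is concave and the limit is $C^1$, so difference quotients converge too. That is, $\ell^2f_{\lceil\ell y\rceil}\to F_*(y)$ locally uniformly on $(0,1)$. Since $\sum if_i\to1=\int yF_*$, Scheffé's lemma gives

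$$\sum_ii\,|f_i-\ell^{-2}F_*(i/\ell)|\to0.$$

With Proposition 5.3, this proves (1.3).

**Proof of (1.4).** We now know that $\int_{2s}^{4s}b_2f_2\,dt=N(2s)-N(4s)\gtrsim1/s$. So $f_2\gtrsim s^{-2}$ at some time in $[2s,4s]$. By (5.1) and Lemma 5.2,

$$p^s(t)\le Cs^2\pi(s)f(t)\qquad(t\ge4s).$$

Hence $c^o\le Cf$. Let $n=\lfloor T^\theta\rfloor$. By (4.6) and (5.2), $c_{n+1}\lesssim T^{-2}$ on $[T,2T]$.

On the same interval, Proposition 5.3, Hölder's inequality and the convergence of $f$ give

$$A_n\asymp T^{\alpha-1},\qquad \frac{qN_n}{A_n}\sim q\,\ell^{-\alpha}\frac{\int F_*}{\int y^\alpha F_*}=\frac{q}{1-\alpha}\,\ell^{-\alpha}.$$

The last equality is the identity $us^\alpha=1/(1-\alpha)$ of Theorem 2.

Apply Lemma 3.2 with $\zeta$ equal to the infimum of $qN_n/A_n$ on $[T,(1+\varepsilon)T]$, and then with $\zeta$ equal to the supremum. The error is $O(T^{3\theta-1-\alpha})=o(T^{-\alpha})$. Letting $T\to\infty$ and then $\varepsilon\to0$ proves (1.4). ∎

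## References

- [BCP] J. M. Ball, J. Carr, O. Penrose, *The Becker–Döring cluster equations: basic properties and asymptotic behaviour of solutions*, Comm. Math. Phys. 104 (1986).
- [CD1] J. G. Conlon, M. Dabkowski, *On global asymptotic stability for the LSW model with subcritical initial data*, arXiv:1810.09196.
- [CD2] J. G. Conlon, M. Dabkowski, *On global asymptotic stability for the diffusive Carr–Penrose model*, arXiv:2202.13988.
- [CDW] J. G. Conlon, M. Dabkowski, J. Wu, *On large time behavior and selection principle for a diffusive Carr–Penrose model*, arXiv:1411.2007.
- [CEL1] J. A. Cañizo, A. Einav, B. Lods, *Trend to equilibrium for the Becker–Döring equations: an analogue of Cercignani's conjecture*, arXiv:1509.07631.
- [CEL2] J. A. Cañizo, A. Einav, B. Lods, *Uniform moment propagation for the Becker–Döring equation*, arXiv:1706.03524.
- [CL] J. A. Cañizo, B. Lods, *Exponential convergence to equilibrium for subcritical solutions of the Becker–Döring equations*, J. Differential Equations 255 (2013).
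- [CN] J. G. Conlon, B. Niethammer, *On global stability for Lifschitz–Slyozov–Wagner like equations*, arXiv:1112.0588.
- [Co] J. G. Conlon, *Bounds on coarsening rates for the Lifschitz–Slyozov–Wagner equation*, Arch. Ration. Mech. Anal. 201 (2011).
- [HY] E. Hingant, R. Yvinec, *Deterministic and stochastic Becker–Döring equations: past and recent mathematical developments*, arXiv:1609.00697.
- [JN] P.-E. Jabin, B. Niethammer, *On the rate of convergence to equilibrium in the Becker–Döring equations*, J. Differential Equations 191 (2003).
- [KM] S. Karlin, J. McGregor, *Coincidence properties of birth and death processes*, Pacific J. Math. 9 (1959).
- [LM] Ph. Laurençot, S. Mischler, *From the Becker–Döring to the Lifshitz–Slyozov–Wagner equations*, J. Stat. Phys. 106 (2002).
- [LS] I. M. Lifshitz, V. V. Slyozov, *The kinetics of precipitation from supersaturated solid solutions*, J. Phys. Chem. Solids 19 (1961).
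- [MP1] R. W. Murray, R. L. Pego, *Polynomial decay to equilibrium for the Becker–Döring equations*, arXiv:1509.01762.
- [MP2] R. W. Murray, R. L. Pego, *Cutoff estimates for the Becker–Döring equations*, arXiv:1609.07965.
- [N] B. Niethammer, *On the evolution of large clusters in the Becker–Döring model*, J. Nonlinear Sci. 13 (2003).
- [NP] B. Niethammer, R. L. Pego, *Non-self-similar behavior in the LSW theory of Ostwald ripening*, J. Stat. Phys. 95 (1999).
- [NV] B. Niethammer, J. J. L. Velázquez, *On the convergence to the smooth self-similar solution in the LSW model*, Indiana Univ. Math. J. 55 (2006).
- [P1] O. Penrose, *Metastable states for the Becker–Döring cluster equations*, Comm. Math. Phys. 124 (1989).
- [P2] O. Penrose, *The Becker–Döring equations at large times and their connection with the LSW theory of coarsening*, J. Stat. Phys. 89 (1997).
- [Sc] A. Schlichting, *Macroscopic limit of the Becker–Döring equation via gradient flows*, arXiv:1607.08735.
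- [Sl] M. Slemrod, *Trend to equilibrium in the Becker–Döring cluster equations*, Nonlinearity 2 (1989).
- [V] J. J. L. Velázquez, *The Becker–Döring equations and the Lifshitz–Slyozov theory of coarsening*, J. Stat. Phys. 92 (1998).
- [W] C. Wagner, *Theorie der Alterung von Niederschlägen durch Umlösen*, Z. Elektrochem. 65 (1961).
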